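\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
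\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Homotopy groups of conjugate surfaces]%
{Higher homotopy groups of conjugate algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a Galois conjugate of an aspherical smooth projective
surface need not be aspherical, answering a question of Catanese.
Our surfaces are covers of compact ball quotients, branched along
arrangements of totally geodesic curves. On one of two conjugate
surfaces, the arrangement bounds a triangle, and this produces a
non-zero element of $\pi_2$. On the other, the curves are almost
orthogonal, and the surface carries a locally $\CAT(-1)$ metric.

The same construction yields a smooth projective surface whose
fundamental group is word-hyperbolic but not residually finite.
It also shows that every cocompact arithmetic lattice of simple type
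in $\PU(n,1)$, $n\ge 2$, has a quasiconvex subgroup which is not
separable.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

\subsection{Background}
\label{subsec:back}
A basic problem in the topology of algebraic varieties is to decide
which invariants of a complex projective variety $X$ can be recovered
from its equations by algebraic means. The standard test is
conjugation: applying a field automorphism $\sigma\in\Aut(\C)$ to the
coefficients of the equations gives a new variety, $X^{\sigma}$.
The two varieties have the same Betti numbers, and even the same
profinite homotopy type \cite{AM}. Serre \cite{Se} discovered that
their fundamental groups may nevertheless differ, and Abelson
\cite{Ab} found conjugate varieties with the same finite fundamental
group, but with different homotopy types.

Here we consider the simplest property of the higher homotopy groups,
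namely, their vanishing. Catanese \cite{Ca1, Ca2} asked whether every
conjugate of a projective $K(\pi,1)$ is again a $K(\pi,1)$, possibly
for a different group. This is so for the familiar examples: curves,
abelian varieties, Kodaira fibrations, and arithmetic quotients of
Hermitian domains all have conjugates of the same kind. In particular,
in the pairs of conjugate varieties with distinct fundamental groups
constructed by Milne and Suh \cite{MS}, Stover \cite{St}, and Bauer,
Catanese and Grunewald \cite{BCG}, both members are aspherical.

One ingredient comes from the theory of hyperplane arrangements, where
the failure of asphericity can often be located precisely. Hattori
\cite{Ha} identified the complement of a generic affine arrangement,
up to homotopy, with a skeleton of a torus. Papadima and Suciu
\cite{PS} extended his results to hypersolvable arrangements. Their
idea is to compare the complement with an aspherical model which has
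the same intersections in codimension two. The first non-trivial
higher homotopy group then comes from the cells of the model that the
complement lacks. For three lines bounding a triangle, the model is the
Boolean arrangement in $\C^3$, and exactly one $3$-cell is missing.
The use of such a triangle as a local obstruction to asphericity goes
back to Falk and Randell \cite{FR}.

\subsection{Results}
\label{subsec:results}
We carry this obstruction over to arrangements of totally geodesic
curves in compact quotients of the complex $2$-ball. The crossings of
the curves are algebraic data, and they survive conjugation. A triangle
in the universal cover, and the missing cell that goes with it, need
not survive. This leads to a negative answer to Catanese's question.

\begin{theorem}
\label{thm:main}
Let $\sigma$ be an automorphism of $\C$ which moves some totally real
algebraic number. Then there is a smooth, connected, projective surface
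$S$, defined over a number field, with the following properties.
\begin{enumerate}
\item \label{m1}
$S$ is not aspherical. It contains a smoothly embedded $2$-sphere of
self-intersection $-2$, which generates a free $\Z\pi_1(S)$-submodule
of $\pi_2(S)$.
\item \label{m2}
$S^{\sigma}$ is aspherical. It admits a locally $\CAT(-1)$ metric, and
so $\pi_1(S^{\sigma})$ is torsion-free and word-hyperbolic.
\end{enumerate}
\end{theorem}

Dimension two is the smallest possible. Products with curves of
positive genus give examples in all higher dimensions.

The mechanism is as follows. If two geodesic curves meet at an angle
$\theta$, then their conjugates meet at an angle $\theta'$ with
$\cos^2\theta'=\sigma(\cos^2\theta)$. We start with three curves
bounding a triangle, chosen so that all three conjugate angles are close
to $\pi/2$. No triangle in the ball has such angles. After passing to a
finite cover, we take a $(\Z/2)^3$-cover branched along the curves. In
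\S\ref{sec:triangles}, we show that the triangle lifts to a sphere.
In \S\ref{sec:orth}, we show that a cover branched along a sparse,
almost orthogonal arrangement is negatively curved. The two halves are
put together in \S\ref{sec:conj}.

The proof relies on three published results, stated below as
Theorems \ref{thm:st}, \ref{thm:gromov} and \ref{thm:milne}. They
concern the existence of the branched covers, their curvature, and the
conjugates of Shimura varieties.

\subsection{Applications}
\label{subsec:appl}
The sphere in $S$ lifts to every finite cover. It therefore leaves a
trace in the finite covers of $S^{\sigma}$, although $S^{\sigma}$
contains no essential sphere. In \S\ref{sec:finite}, we draw two
consequences for the finite quotients of hyperbolic groups.

The first projective groups which are not residually finite were
constructed by Toledo \cite{To}, and further ones by Catanese and
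Koll\'ar \cite{CK}, using lattices of higher rank. A word-hyperbolic
group which is not residually finite was found only recently
\cite{OAI}. We show, independently of that example, that a group can
be projective, hyperbolic, and not residually finite.

\begin{theorem}
\label{thm:nonrf}
For every prime $p$, there is a smooth projective surface whose
fundamental group is word-hyperbolic, and has a central subgroup of
order $p$ contained in all subgroups of finite index.
\end{theorem}

A subset of a group is \emph{separable} if it is closed in the profinite
topology. Bergeron, Haglund and Wise \cite{BHW} proved that all
quasiconvex subgroups of a cocompact, arithmetic, real hyperbolic
lattice of simple type are separable. The complex hyperbolic analogue
always fails.

\begin{theorem}
\label{thm:qcerf}
Every cocompact arithmetic lattice of simple type in $\PU(n,1)$,
$n\ge 2$, contains a quasiconvex subgroup which is not separable.
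\end{theorem}

Here, \emph{simple type} means that the lattice is defined by a
Hermitian form over a CM field. The proof of Theorem~\ref{thm:qcerf}
does not involve branched covers.

\section{Arrangements in the complex ball}
\label{sec:ball}

We begin by fixing notation, and by showing how congruence subgroups
can be used to thin out an arrangement.

\subsection{Lines and angles}
\label{subsec:lines}
Let $h$ be a Hermitian form of signature $(2,1)$ on $\C^3$, and let
$\B\subset\P^2$ be the ball of negative directions. We give $\B$ the
invariant K\"ahler metric $g$ with sectional curvatures between $-4$
and $-1$. A \emph{line} in $\B$ is a set $L=\B\cap\P(n^{\perp})$, where
$h(n,n)>0$. The lines are precisely the complete, connected, totally
geodesic complex curves in $\B$.

Denote by $P_L$ the $h$-orthogonal projection of $\C^3$ onto $\C n$.
For lines $L$ and $M$, with normal vectors $n$ and $m$, set
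\begin{equation}
\label{eq:c}
c(L,M)=\tr(P_LP_M)=\frac{|h(n,m)|^2}{h(n,n)\,h(m,m)}.
\end{equation}
Clearly, $c(L,L)=1$. Distinct lines meet if and only if $c(L,M)<1$.
They then meet transversely, in a single point, and
$c(L,M)=\cos^2\theta$, where $\theta\in(0,\pi/2]$ is the Hermitian
angle between their tangent lines.

\begin{lemma}
\label{lem:notriangle}
There are no lines $L_1,L_2,L_3$ with $c(L_i,L_j)<1/4$ for all $i\ne j$.
\end{lemma}

\begin{proof}
The Gram matrix of the unit normal vectors would have diagonal entries
equal to $1$, and all other entries of modulus less than $1/2$. Such a
$3\times 3$ matrix is positive definite, whereas $h$ is indefinite.
\end{proof}

\subsection{Congruence ball quotients}
\label{subsec:cong}
Let $E\subset\C$ be a CM field, with maximal totally real subfield
$F\ne\Q$. Let $h$ be a Hermitian form on $E^3$ which has signature
$(2,1)$ for the given embedding of $F$, and is definite for all the
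other embeddings. Let $\Gamma$ be a congruence subgroup of $\SU(h)(F)$,
with torsion-free image in $\PU(2,1)$. Then $X=\Gamma\bs\B$ is a smooth
projective surface. We call it a \emph{congruence ball quotient},
attached to the extension $E/F$.

An \emph{arrangement} in $\B$ is a locally finite set of lines. Call a
line $L$ \emph{rational} if it has a normal vector $n\in E^3$. In that
case, the orbit $\Gamma L$ is an arrangement. Indeed, the vectors
$\gamma n$ lie in a lattice of $E^3\otimes_{\Q}\R$ and are bounded at
the definite places, and those for which $\gamma L$ meets a given
compact set are bounded at the remaining place, too. Thus, the image of
$L$ in $X$ is an irreducible algebraic curve.

The next lemma is a version of a standard separability argument;
compare \cite{BHW}. Given $r>0$, say that two lines are
\emph{$r$-close} if some closed ball of radius $r$ meets both of them.

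\begin{lemma}
\label{lem:sep}
Let $\Gamma\bs\B$ be a congruence ball quotient, $\A$ a
$\Gamma$-invariant arrangement, and $r>0$. Then $\Gamma$ has a normal
congruence subgroup $\Gamma_1$ such that, for all $L,M\in\A$ and
$\gamma\in\Gamma_1$:
\begin{enumerate}
\item \label{s1}
If $L$ and $\gamma L$ are $r$-close, then $\gamma L=L$.
\item \label{s2}
If both $M$ and $\gamma M$ are $r$-close to $L$, then
$c(L,\gamma M)=c(L,M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Gamma$ is cocompact and $\A$ is locally finite, there are only
finitely many $\Gamma$-orbits of lines in $\A$, and of $r$-close pairs
of such lines. Choose $N$ with $\Gamma\subset\GL_3(\OO_E[1/N])$. Let
$R\subset\C$ be the ring generated by $\OO_E[1/N]$ and by the entries
of all the matrices $P_L$, $L\in\A$. This ring is finitely generated,
since $P_{\gamma L}=\gamma P_L\gamma^{-1}$.

Consider the following finite list of non-zero elements of $R$: the
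differences between distinct values of $c$ on $r$-close pairs, and one
non-zero entry of $P_L-P_M$, for one representative $(L,M)$ of each
orbit of $r$-close pairs with $L\ne M$. A finitely generated domain has
zero Jacobson radical and finite residue fields. So there is a maximal
ideal $\m$ containing no element of the list, and $R/\m$ is finite.

Let $\Gamma_1$ be the kernel of $\Gamma\to\GL_3(R/\m)$. It contains the
kernel of reduction modulo the characteristic of $R/\m$, and so it is a
congruence subgroup. For $\gamma\in\Gamma_1$ and $M\in\A$, we have
$P_{\gamma M}\equiv P_M \bmod\m$.

\eqref{s1} By the choice of $\m$, and by conjugating with elements of
$\Gamma$, the projections attached to two distinct $r$-close lines are
never congruent modulo $\m$.

\eqref{s2} By \eqref{eq:c}, the two values are congruent modulo $\m$.
Both are values of $c$ on $r$-close pairs, and hence they are equal.
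\end{proof}

\subsection{Kummer covers}
\label{subsec:kummer}
Let $B_1,B_2,B_3$ be non-empty smooth divisors on a smooth projective
surface $X$, whose sum is reduced and has normal crossings. Suppose
that each line bundle $\OO(B_i)$ has a square root. A choice of square
root determines a double cover of $X$ branched along $B_i$. We call the
fiber product, $S\to X$, of the three double covers a \emph{Kummer
cover} branched along $(B_1,B_2,B_3)$.

The surface $S$ is smooth and projective. It is also connected: the
group $(\Z/2)^3$ permutes its components transitively, and each of the
three standard generators has a fixed point.

The square roots we need are supplied by the following theorem.

\begin{thm}[Stover and Toledo \cite{ST}]
\label{thm:st}
Let $Y$ be a congruence ball quotient, and let $C\subset Y$ be a
smooth, totally geodesic curve. For every integer $d\ge 2$, there is a
connected finite \'etale cover $Y'\to Y$ such that the pull-back of the
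class of $C$ is divisible by $d$ in $H^2(Y';\Z)$.
\end{thm}

This is the result underlying the cyclic branched covers of \cite{ST}.
It rests on work of Bergeron, Millson and Moeglin \cite{BMM}, by which
the class of $C$ becomes a rational combination of products of classes
of degree one, on a suitable congruence cover. For $d=2$, it follows
that the pull-back of $\OO(C)$ is a square, by the Lefschetz theorem on
$(1,1)$-classes and the divisibility of $\Pic^0(Y')$.

\section{Triangles and the second homotopy group}
\label{sec:triangles}

In this section, we find the missing $3$-cell that corresponds to a
triangle, and show that its boundary stays essential in a compact
surface.

\subsection{The affine model}
\label{subsec:model}
Let $\Delta\subset\R^2$ be a triangle, with barycentric coordinates
$f_1,f_2,f_3$. Extend these to affine functions on $\C^2$. The map
$(f_1,f_2,f_3)$ identifies $\C^2$ with the plane $w_1+w_2+w_3=1$ in
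$\C^3$. It exhibits the three lines $f_i=0$ as a generic section of the
Boolean arrangement, as in \cite{Ha, PS}.

The $(\Z/2)^3$-cover $w_i=u_i^2$ of $\C^3$ is again $\C^3$, and so it
is contractible. Its restriction to the plane is the quadric
\begin{equation}
\label{eq:quadric}
Q=\{u\in\C^3\mid u_1^2+u_2^2+u_3^2=1\}.
\end{equation}
Up to homotopy, $\C^3$ is obtained from $Q$ by attaching one $3$-cell,
the real unit ball. The boundary of this cell is the sphere
$\Sigma=Q\cap\R^3$, made up of eight copies of $\Delta$.

Now realize $\B$ as the unit ball in $\C^2$. If $\Delta\subset
\B\cap\R^2$, we say that the lines $L_i=\B\cap\{f_i=0\}$ \emph{bound
the triangle} $\Delta$.

\begin{prop}
\label{prop:sphere}
Let $X$ be a smooth compact quotient of $\B$, and let $S\to X$ be a
Kummer cover, branched along $(B_1,B_2,B_3)$. Let $L_1,L_2,L_3$ be
lines bounding a triangle $\Delta$. Assume there is an open ball
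$U\supset\Delta$ which embeds in $X$, and on which $B_i$ pulls back to
$L_i\cap U$, for each $i$. Then:
\begin{enumerate}
\item \label{p1}
$S$ contains a smoothly embedded $2$-sphere $\Sigma$, with
$\Sigma\cdot\Sigma=-2$.
\item \label{p2}
The $\Z\pi_1(S)$-submodule of $\pi_2(S)$ generated by $\Sigma$ is free,
of rank one.
\item \label{p3}
There is a class $u\in H^2(S;\Z)$ with $\langle u,[\Sigma]\rangle=1$.
\end{enumerate}
\end{prop}

\begin{proof}
\eqref{p1} On $U$, every holomorphic line bundle is trivial, and every
invertible holomorphic function has a square root. Hence, the part of
$S$ over $U$ is given by the equations $u_i^2=f_i$. It is thus an open
subset of the quadric \eqref{eq:quadric}, and it contains
$\Sigma=Q\cap\R^3$, since $\Delta\subset U$.

Multiplication by $\sqrt{-1}$ identifies the tangent bundle of $\Sigma$
with its normal bundle. The resulting orientation of $Q$ is opposite to
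the complex one. Therefore, $\Sigma\cdot\Sigma=-\chi(\Sigma)=-2$.

\eqref{p2} The lifts of $\Sigma$ to the universal cover
$\widetilde{S}$ are pairwise disjoint, and $\pi_1(S)$ permutes them
simply transitively. Each has self-intersection $-2$. So their classes
are linearly independent in $H_2(\widetilde{S})=\pi_2(S)$.

\eqref{p3} If $[\Sigma]=kx$ modulo torsion, then $-2=k^2\,x\cdot x$,
and so $k=\pm1$. Thus, $[\Sigma]$ is primitive modulo torsion, and the
universal coefficient theorem gives $u$.
\end{proof}

\section{Almost orthogonal arrangements}
\label{sec:orth}

We now turn to the opposite situation, in which no cell is missing.
For orthogonal arrangements, this is the content of the following
theorem, which we state only in the case needed here.

\begin{thm}[Gromov \cite{Gr}, Charney and Davis \cite{CD},
Allcock \cite{Al}]
\label{thm:gromov}
Let $Y$ be a closed Riemannian $4$-manifold, with sectional curvature
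at most $\kappa<0$. Let $C$ be a finite union of closed, totally
geodesic surfaces, which meet only in pairs, with mutually orthogonal
tangent planes. Let $T\to Y$ be a finite cover branched along $C$,
modeled on $(z,w)\mapsto(z^2,w)$ over the smooth points of $C$, and on
$(z,w)\mapsto(z^2,w^2)$ over the crossings. Then the induced length
metric on $T$ is locally $\CAT(\kappa)$.
\end{thm}

\subsection{Straightening a crossing}
\label{subsec:straight}
Right angles are preserved by conjugation, and so they are of no use to
us. However, strictly negative curvature leaves room to correct a small
defect in the angle, by changing the metric.

Let $\B_r$ be the closed $g$-ball of radius $r$ about the origin of
$\B\subset\C^2$. Set $w_t=(\sin t,\cos t)$, and consider the lines
$L=\B\cap\C e_1$ and $M_t=\B\cap\C w_t$, for $0\le t<\pi/2$. We have
$c(L,M_t)=\sin^2t$. Every pair of distinct, intersecting lines is
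isometric to one of the pairs $(L,M_t)$.

\begin{lemma}
\label{lem:straight}
There is a constant $\eps\in(0,1/4)$ such that, whenever
$\sin^2t<\eps$, the ball $\B$ carries a Riemannian metric $g_t$ for
which:
\begin{enumerate}
\item \label{g1}
$g_t=g$ outside a compact subset of the interior of $\B_2$.
\item \label{g2}
The sectional curvature of $g_t$ is at most $-1/2$.
\item \label{g3}
$L$ and $M_t$ are totally geodesic, and they meet orthogonally.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be the closed shell between the spheres of radii $1$ and $2$.
Choose smooth functions $\alpha$ and $\beta$ on $\B$, with disjoint
compact supports, as follows. The function $\alpha$ equals $1$ near
$K\cap L$, and its support misses $M_0$. The function $\beta$ equals
$1$ near $K\cap M_0$, and its support misses $L$. For small $t$, the
same conditions hold with $M_t$ in place of $M_0$.

Let $A_t$ be the linear map which fixes $e_1$ and sends $w_t$ to
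$e_2$. Let $R_t$ be the real rotation sending $w_t$ to $e_2$; it is an
isometry of $\B$. Define
\[
\phi_t(z)=A_tz+\alpha(z)\,(z-A_tz)+\beta(z)\,(R_tz-A_tz).
\]
As $t\to0$, the maps $\phi_t$ converge to the identity in the
$C^{\infty}$ topology on $\B_3$. So, for small $t$, the pull-back
$\phi_t^*g$ is a Riemannian metric on the interior of $\B_3$.

On $L$, we have $\beta=0$ and $A_tz=z$, and so $\phi_t(z)=z$. On
$M_t$, we have $\alpha=0$ and $A_tz=R_tz$, and so $\phi_t(z)=R_tz$.
Thus, $\phi_t$ carries $L$ into $L$ and $M_t$ into $M_0$. It follows
that $L$ and $M_t$ are totally geodesic and orthogonal for
$\phi_t^*g$. Moreover, $\phi_t$ equals the identity on a neighborhood
of $K\cap L$, and it equals $R_t$ on a neighborhood of $K\cap M_t$.
Hence, $\phi_t^*g=g$ on both neighborhoods.

Let $\chi\colon\B\to[0,1]$ be smooth, equal to $1$ near $\B_1$, and
supported in the interior of $\B_2$. Put
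\[
g_t=\chi\,\phi_t^*g+(1-\chi)\,g.
\]
Part~\eqref{g1} is clear. Part~\eqref{g2} holds for small $t$, since
$g_t\to g$ in the $C^2$ topology on $\B_2$. Near each point of
$L\cup M_t$, the metric $g_t$ coincides with either $g$ or
$\phi_t^*g$, and near the origin it coincides with $\phi_t^*g$. This
proves Part~\eqref{g3}.
\end{proof}

We fix the constant $\eps$ from now on. Note that it does not depend
on any lattice.

\begin{definition}
\label{def:almost}
An arrangement $\A$ in $\B$ is \emph{almost orthogonal} if no closed
ball of radius $4$ meets three distinct lines of $\A$, and
$c(L,M)<\eps$ whenever $L,M\in\A$ are distinct and intersect.
\end{definition}

\begin{prop}
\label{prop:aspherical}
Let $Y$ be a smooth compact quotient of $\B$, and let $T\to Y$ be a
Kummer cover. Assume that the preimage in $\B$ of the branch locus is
the union of the lines of an almost orthogonal arrangement. Then $T$
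admits a locally $\CAT(-1)$ metric. In particular, $T$ is aspherical,
and $\pi_1(T)$ is torsion-free and word-hyperbolic.
\end{prop}

\begin{proof}
Let $x\ne y$ be two crossing points of the arrangement. At least three
distinct lines pass through $x$ or $y$, and so the distance from $x$ to
$y$ exceeds $4$. Hence, the closed balls of radius $2$ about the
crossing points are pairwise disjoint, and each of them meets just two
lines. As the deck group acts freely, these balls project to pairwise
disjoint, embedded balls in $Y$, one for each node of the branch locus.

On each of these finitely many balls, replace $g$ by the metric from
Lemma~\ref{lem:straight}. We obtain a metric on $Y$ of curvature at
most $-1/2$, for which the components of the branch locus are totally
geodesic and meet orthogonally. By Theorem~\ref{thm:gromov}, the
induced metric on $T$ is locally $\CAT(-1/2)$; rescale it. The last
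assertions follow from the Cartan--Hadamard theorem and the compactness
of $T$; see \cite{BH}.
\end{proof}

\section{Conjugate arrangements}
\label{sec:conj}

We are ready to construct an arrangement which bounds a triangle, and
whose conjugate is almost orthogonal.

\subsection{Conjugates of ball quotients}
\label{subsec:conjball}
Let $\sigma\in\Aut(\C)$. Conjugation by $\sigma$ is a self-equivalence
of the category of complex varieties. It preserves smoothness,
connectedness, finite \'etale covers, and Kummer covers. It gives a
bijection $x\mapsto x^{\sigma}$ on closed points, and
$\sigma$-semilinear bijections $T_xX\to T_{x^{\sigma}}X^{\sigma}$. In
particular, an endomorphism $\iota$ of $T_xX$ has a conjugate,
$\iota^{\sigma}$, with $\tr\iota^{\sigma}=\sigma(\tr\iota)$.

We need the following case of the theorem on conjugates of Shimura
varieties, due in general to Kazhdan, Borovoi and Milne.

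\begin{thm}[see \cite{Mi} and \cite{MS}]
\label{thm:milne}
If $X$ is a congruence ball quotient attached to $E/F$, then
$X^{\sigma}$ is also a congruence ball quotient attached to $E/F$, for
some Hermitian form and some embedding of $E$ in $\C$.
\end{thm}

Indeed, the general theorem presents $X^{\sigma}$ as the quotient by a
congruence subgroup of a simply connected $F$-group $H'$. This group
is isomorphic to $\SU(h)$ at all finite places, and its real
localizations are those of $\SU(h)$, permuted. Thus, $H'$ is the
special unitary group of a central simple algebra of degree $3$ over
$E$. This algebra splits at every place, and so $H'=\SU(h')$, for a
Hermitian form $h'$ on $E^3$.

\begin{prop}
\label{prop:angle}
Let $X_1$ be a connected finite \'etale cover of a congruence ball
quotient. Let $L_1$ and $L_2$ be rational lines, whose images
$D_1,D_2\subset X_1$ are smooth. Then:
\begin{enumerate}
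\item \label{a1}
The curves $D_i^{\sigma}$ are totally geodesic in the ball quotient
$X_1^{\sigma}$.
\item \label{a2}
Suppose that $L_1$ and $L_2$ cross at a point $x$, with image
$p\in X_1$. Then the angle $\theta'$ between $D_1^{\sigma}$ and
$D_2^{\sigma}$ at $p^{\sigma}$ satisfies
$\cos^2\theta'=\sigma(c(L_1,L_2))$.
\end{enumerate}
\end{prop}

\begin{proof}
\eqref{a1} Write $X_1=\Gamma_1\bs\B$. The reflection $r_i=1-2P_{L_i}$
is an $F$-rational element of the unitary group of $h$. Therefore,
$\Lambda_i=\Gamma_1\cap r_i\Gamma_1r_i$ has finite index in $\Gamma_1$,
and $r_i$ induces an involution $\rho_i$ of the finite \'etale cover
$Z_i=\Lambda_i\bs\B$ of $X_1$. The image $\widehat{D}_i\subset Z_i$ of
$L_i$ is a component of the fixed locus of $\rho_i$, and it maps onto
$D_i$.

By Theorem~\ref{thm:milne}, both $X_1^{\sigma}$ and $Z_i^{\sigma}$ are
ball quotients. The involution $\rho_i^{\sigma}$ is holomorphic, and
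hence it is an isometry. So the component $\widehat{D}_i^{\sigma}$ of
its fixed locus is totally geodesic, and the same is true of its image,
$D_i^{\sigma}$.

\eqref{a2} Let $\iota_i$ be the orthogonal reflection of $T_pX_1$ in
the complex line $T_pD_i$. Under the \'etale map $Z_i\to X_1$, it
corresponds to the differential of $\rho_i$ at the image of $x$.
Hence, $\iota_i^{\sigma}$ corresponds to a differential of the isometry
$\rho_i^{\sigma}$. It is thus a unitary involution whose fixed line is
$T_{p^{\sigma}}D_i^{\sigma}$, that is, the orthogonal reflection in
this line.

The product of the orthogonal reflections in two complex lines of
$\C^2$, at an angle $\theta$, has trace $4\cos^2\theta-2$. Therefore,
\[
4\cos^2\theta'-2=\tr(\iota_1^{\sigma}\iota_2^{\sigma})
=\sigma\big(\tr(\iota_1\iota_2)\big)=4\,\sigma(c(L_1,L_2))-2.\qedhere
\]
\end{proof}

\subsection{The construction}
\label{subsec:construct}
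The next theorem is the source of all the results stated in the
Introduction.

\begin{theorem}
\label{thm:construct}
Let $X=\Gamma\bs\B$ be a congruence ball quotient, and assume that
$\sigma$ is not the identity on the field $F\subset\C$. Then there are
rational lines $L_1,L_2,L_3$, and a subgroup $\Gamma_1\subset\Gamma$ of
finite index, with the following properties. Write $D_i$ for the image
of $L_i$ in $X_1=\Gamma_1\bs\B$, and set $Y_1=X_1^{\sigma}$ and
$C_i=D_i^{\sigma}$.
\begin{enumerate}
\item \label{c1}
The lines $L_i$ bound a triangle $\Delta$. There is an open ball
$U\supset\Delta$ which embeds in $X_1$, such that $L_i$ is the only
line of $\Gamma_1L_i$ meeting $U$.
\item \label{c2}
$Y_1$ is a congruence ball quotient, and $C_1,C_2,C_3$ are distinct,
smooth, connected, totally geodesic curves.
\item \label{c3}
The lines lying over $C_1\cup C_2\cup C_3$ form an almost orthogonal
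arrangement. In particular, $C_1+C_2+C_3$ has normal crossings.
\end{enumerate}
\end{theorem}

\begin{proof}
We first choose the lines. Take an orthogonal basis of $E^3$, so that
$h$ is diagonal, with coefficients in $F$. After rescaling the
coordinates by real factors, $\B$ becomes the unit ball in $\C^2$, and
positive vectors in $F^3$ define lines with real equations.

Fix three real vectors which are normal to the sides of some triangle
in $\B\cap\R^2$. The set $F^3$ is dense in $\prod_v\R^3$, where $v$
runs over the real embeddings of $F$. So we may choose
$n_1,n_2,n_3\in F^3$ close to the three fixed vectors for the given
embedding, and close to the three orthogonal basis vectors for every
other embedding. Bounding a triangle is an open condition, and so the
corresponding lines $L_i$ still bound a triangle, $\Delta$. The numbers
$c_{ij}=c(L_i,L_j)$, $i\ne j$, belong to $F$, and by \eqref{eq:c} their
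images under all the other embeddings are as small as we please. The
restriction of $\sigma$ to $F$ is one of those other embeddings. Thus,
we may assume that
\begin{equation}
\label{eq:small}
0\le\sigma(c_{ij})<\eps,\quad\text{for all $i\ne j$}.
\end{equation}

Next, we isolate the triangle. Let $U\supset\Delta$ be an open ball, of
radius $r$. Apply Lemma~\ref{lem:sep}\eqref{s1} to the arrangement
$\bigcup_i\Gamma L_i$, with this value of $r$. Then shrink the
resulting congruence subgroup, so as to exclude the finitely many
elements $\gamma\ne1$ with $\gamma U\cap U\ne\emptyset$. We obtain a
congruence subgroup $\Gamma_0$ such that $U$ embeds in
$X_0=\Gamma_0\bs\B$, the lines of each orbit $\Gamma_0L_i$ are pairwise
disjoint, and $L_i$ is the only one of them meeting $U$. These
properties pass to subgroups. Hence, Part~\eqref{c1} holds for every
$\Gamma_1\subset\Gamma_0$ of finite index, and the curves $D_i$ are
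smooth and connected.

Finally, we thin out the conjugate arrangement. By
Theorem~\ref{thm:milne}, $Y_0=X_0^{\sigma}$ is a congruence ball
quotient, say $Y_0=\Gamma_0'\bs\B'$. By
Proposition~\ref{prop:angle}\eqref{a1}, the conjugates of the images of
the lines $L_i$ are totally geodesic in $Y_0$. Let $\A$ be the
arrangement of all lines of $\B'$ lying over them. Apply
Lemma~\ref{lem:sep} to $\Gamma_0'$ and $\A$, with $r=4$, to get a
congruence subgroup $\Gamma_1'$. Put $Y_1=\Gamma_1'\bs\B'$. The
conjugate of $Y_1$ by $\sigma^{-1}$ is a connected finite \'etale cover
of $X_0$. We write it as $X_1=\Gamma_1\bs\B$, with
$\Gamma_1\subset\Gamma_0$; this defines $\Gamma_1$.

The curves $C_i\subset Y_1$ are smooth, connected and totally geodesic.
So the lines over $C_i$ form a single $\Gamma_1'$-orbit,
$\A_i\subset\A$. Fix $i\ne j$. By
Proposition~\ref{prop:angle}\eqref{a2}, there are intersecting lines
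$M_i\in\A_i$ and $M_j\in\A_j$ with $c(M_i,M_j)=\sigma(c_{ij})$. Every
pair in $\A_i\times\A_j$ is a $\Gamma_1'$-translate of a pair
$(M_i,\gamma M_j)$, with $\gamma\in\Gamma_1'$. Hence, by
Lemma~\ref{lem:sep}\eqref{s2} and \eqref{eq:small},
\begin{equation}
\label{eq:close}
c(M,M')=\sigma(c_{ij})<\eps,\quad
\text{for all $4$-close lines $M\in\A_i$ and $M'\in\A_j$}.
\end{equation}
Since $c(M,M)=1$, the orbits $\A_i$ and $\A_j$ are distinct. This
proves Part~\eqref{c2}.

By Lemma~\ref{lem:sep}\eqref{s1}, two distinct lines from the same
orbit $\A_i$ are never $4$-close. So two distinct intersecting lines
belong to different orbits, and \eqref{eq:close} applies to them. If a
closed ball of radius $4$ met three distinct lines, there would be one
from each orbit. Then \eqref{eq:close} would contradict
Lemma~\ref{lem:notriangle}, since $\eps<1/4$. This proves
Part~\eqref{c3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
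Let $F\subset\R$ be generated by a totally real number which $\sigma$
moves, and let $E=F(\sqrt{-1})$. Choose $a\in F$ which is positive, and
whose other conjugates are negative. The form
$|z_1|^2+|z_2|^2-a|z_3|^2$ defines a congruence ball quotient, $X$.
Apply Theorem~\ref{thm:construct} to it.

By Theorem~\ref{thm:st}, applied to each of the three curves $C_i$,
there is a connected finite \'etale cover $Y_2\to Y_1$ on which the
three bundles $\OO(C_i)$ become squares. Let $T\to Y_2$ be a Kummer
cover, branched along the full preimages of $C_1,C_2,C_3$. The
arrangement lying over the branch locus is the one from
Theorem~\ref{thm:construct}\eqref{c3}. So
Proposition~\ref{prop:aspherical} applies to $T$.

Define $S=T^{\sigma^{-1}}$. Then $S^{\sigma}=T$, which proves
Part~\eqref{m2}. The surface $S$ is a Kummer cover of a finite \'etale
cover $X_2=\Gamma_2\bs\B$ of $X_1$, with $\Gamma_2\subset\Gamma_1$. It
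is branched along the full preimages of $D_1,D_2,D_3$. The $i$-th
branch divisor pulls back to the union of the lines of $\Gamma_1L_i$.
By Theorem~\ref{thm:construct}\eqref{c1}, the hypotheses of
Proposition~\ref{prop:sphere} are satisfied, and Part~\eqref{m1}
follows.

It remains to see that $S$ is defined over $\overline{\Q}$. This is
true of the Shimura variety $X$, and hence of its finite \'etale covers
and of their automorphism groups, which are finite. So it is true of
the curves $D_i$, since they are images of components of fixed loci of
involutions. Finally, $S$ is the normalization of $X_1$ in a finite
\'etale cover of the complement of these curves.
\end{proof}

\begin{example}
\label{ex:sqrt2}
Take $F=\Q(\sqrt2)$, and let $\sigma(\sqrt2)=-\sqrt2$. Set
$b=-\frac38(1+q\sqrt2)$, where $q$ is a rational number close to
$1/\sqrt2$. Then $b$ is close to $-3/4$, while $\sigma(b)$ is close to
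$0$. Let $h$ be the form with matrix
\[
\begin{pmatrix}1&b&b\\ b&1&b\\ b&b&1\end{pmatrix}.
\]
The eigenvalues are $1-b$, $1-b$ and $1+2b$. So $h$ has signature
$(2,1)$, and its conjugate is positive definite. The lines normal to
the three basis vectors bound an equilateral triangle, and
$c_{ij}=b^2$. The conjugate curves meet at an angle whose cosine is
$|\sigma(b)|$, and thus \eqref{eq:small} holds if $q$ is close enough
to $1/\sqrt2$.
\end{example}

\subsection{Comparison with earlier branched covers}
\label{subsec:compare}
Negatively curved branched covers of ball quotients were introduced by
Mostow and Siu \cite{MoS}, and studied further by Zheng \cite{Zh}, and
by Stover and Toledo \cite{ST}. If the branch curves of a Kummer cover
are images of rational lines, and are disjoint or orthogonal, then the
same holds for their conjugates, by Proposition~\ref{prop:angle}. All
conjugates of such a cover are aspherical, by
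Theorem~\ref{thm:gromov}. Crossings at angles other than $\pi/2$ are
therefore essential to our examples.

\begin{remark}
\label{rem:limits}
Our method says nothing about an automorphism which fixes all totally
real algebraic numbers, since such an automorphism does not change the
angles between rational lines. Some restriction on $\sigma$ is
necessary, as complex conjugation preserves the topology of every
variety.
\end{remark}

\section{Finite quotients of hyperbolic groups}
\label{sec:finite}

Conjugate varieties have the same finite covers. We now use this fact
to prove the two applications.

\subsection{Cohomology of finite covers}
\label{subsec:good}
Let $S$ be the surface from Theorem~\ref{thm:main}. Set $T=S^{\sigma}$
and $\pi=\pi_1(T)$.

\begin{prop}
\label{prop:notgood}
For every prime $p$, there is a class $u\in H^2(\pi;\Z/p)$ which
restricts non-trivially to every subgroup of finite index. In
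particular, the torsion-free hyperbolic group $\pi$ is not good, in the
sense of Serre.
\end{prop}

\begin{proof}
Reduce modulo $p$ the class from
Proposition~\ref{prop:sphere}\eqref{p3}. The sphere $\Sigma$ lifts to
every connected finite cover of $S$, and the pull-back of the class
takes the value $1$ on a lift. So this pull-back is never zero.

The schemes $S$ and $T$ are isomorphic. By the comparison theorem for
\'etale cohomology, there is an isomorphism
$H^2(S;\Z/p)\cong H^2(T;\Z/p)$, compatible with pull-back to
corresponding finite covers. Since $T$ is aspherical, the cohomology of
its finite covers is that of the finite-index subgroups of $\pi$. This
gives $u$. Finally, a class which comes from the profinite completion
of $\pi$ vanishes on some subgroup of finite index.
\end{proof}

\subsection{A central extension}
\label{subsec:central}
The class $u$ defines a central extension of $\pi$ by $\Z/p$. We
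realize it as a projective group, by a variant of the construction of
Catanese and Koll\'ar \cite{CK}.

\begin{proof}[Proof of Theorem~\ref{thm:nonrf}]
Identify $\Z/p$ with the group $\mu_p$ of $p$-th roots of unity. Since
$T$ is a smooth surface, the image of $u$ in
$H^2_{\text{\'et}}(T;\mathbb{G}_m)$ is the class of an Azumaya algebra
\cite{Gro}. Consequently, for some $n$, there is an algebraic principal
bundle $\mathcal{P}\to T$, with group $G=\GL_n/\mu_p$, whose
obstruction to lifting to $\GL_n$ is $u$. Concretely, the transition
functions of $\mathcal{P}$ have lifts $g_{ab}$ to $\GL_n$ such that
$g_{ab}g_{bc}g_{ca}$ is a $\mu_p$-valued cocycle representing $u$.
Taking direct sums, we may assume that $n\ge3$.

Let $\GL_n$ act on $\P(\C^n\oplus\C^3)$ through the first summand. The
subgroup $\mu_p$ acts freely on the complement, $V$, of the subspaces
$\P(\C^n)$ and $\P(\C^3)$. These have codimension at least $3$, and so
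$V$ is simply connected. The group $G$ acts on the projective variety
$\overline{W}=\P(\C^n\oplus\C^3)/\mu_p$, and on its smooth open subset
$W=V/\mu_p$.

Form the associated bundles $Z^{\circ}=\mathcal{P}\times_GW$ and
$\overline{Z}=\mathcal{P}\times_G\overline{W}$. The variety
$\overline{Z}$ is projective, since $G$ acts on the graded ring of
$\mu_p$-invariant polynomials which defines $\overline{W}$. The
complement of $Z^{\circ}$ in $\overline{Z}$ has codimension at least
$3$. Hence, a general $2$-dimensional linear section $Z$ of
$\overline{Z}$ is a smooth projective surface, contained in
$Z^{\circ}$. By the Lefschetz theorem for smooth quasi-projective
varieties \cite[Part~II, \S5.1]{GM}, we have
$\pi_1(Z)\cong\pi_1(Z^{\circ})$.

Since $\pi_2(T)=0$, the bundle $Z^{\circ}\to T$ gives an exact sequence
\[
1\to\mu_p\to\pi_1(Z)\to\pi\to1.
\]
The extension is central, because the maps $g_{ab}$ commute with the
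deck transformations of $V\to W$. The group $\pi_1(Z)$ is
quasi-isometric to $\pi$, and so it is word-hyperbolic.

Suppose that some subgroup of finite index in $\pi_1(Z)$ does not
contain $\mu_p$. It then meets $\mu_p$ trivially, and so the extension
splits over a subgroup $\pi'\subset\pi$ of finite index. Let $T'\to T$
be the corresponding cover. The pull-back of $Z^{\circ}$ to $T'$ has a
$\mu_p$-cover which restricts to $V\to W$ on each fiber. Over the
members of a good open cover of $T'$, it is a product with fiber $V$.
Its transition maps have the form $\zeta_{ab}\,g_{ab}$, with
$\zeta_{ab}\in\mu_p$, and they satisfy the cocycle condition. Hence,
$u$ vanishes on $T'$, contradicting Proposition~\ref{prop:notgood}.
\end{proof}

\subsection{Separability in complex hyperbolic lattices}
\label{subsec:qcerf}
Recall that a hyperbolic group is called \emph{QCERF} if all its
quasiconvex subgroups are separable. This property passes to
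quasiconvex subgroups, and it is invariant under commensurability.
Minasyan \cite{Min} proved that, in a QCERF hyperbolic group, every
product $H_1\cdots H_k$ of quasiconvex subgroups is a separable subset.
The triangle provides a product of three subgroups for which this
fails.

\begin{prop}
\label{prop:triple}
In the setting of Theorem~\ref{thm:construct}, there are conjugates
$H_i$ of the subgroups $\pi_1(C_i)\subset\pi_1(Y_1)$ such that
$H_1H_2H_3$ is not separable in $\pi_1(Y_1)$.
\end{prop}

\begin{proof}
Let $p_{ij}\in X_1$ be the image of the vertex $L_i\cap L_j$, and set
$q_{ij}=p_{ij}^{\sigma}$. Let $\Omega\subset\pi_1(Y_1,q_{31})$ be the
set of classes of loops $\beta_1\beta_2\beta_3$, where $\beta_1$ runs
in $C_1$ from $q_{31}$ to $q_{12}$, then $\beta_2$ runs in $C_2$ to
$q_{23}$, and $\beta_3$ runs in $C_3$ back to $q_{31}$. Fix one such
loop, with class $\omega$, and use its initial segments to transport
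the groups $\pi_1(C_i)$ to the base point. This gives subgroups $H_i$
with
\[
\Omega=H_1H_2H_3\,\omega.
\]
It suffices to show that $1$ lies in the profinite closure of $\Omega$,
but not in $\Omega$.

If $1\in\Omega$, then some loop $\beta_1\beta_2\beta_3$ lifts to a
closed loop in the ball. Its three arcs lie on three pairwise
intersecting lines, one over each curve $C_i$. By
Theorem~\ref{thm:construct}\eqref{c3}, these lines contradict
Lemma~\ref{lem:notriangle}.

Now let $N\subset\pi_1(Y_1)$ be a normal subgroup of finite index, with
corresponding cover $Y_N$. The conjugate of $Y_N$ by $\sigma^{-1}$ is a
finite \'etale cover of $X_1$, and thus a quotient of $\B$. The images
of $L_1,L_2,L_3$ in it are irreducible curves over $D_1,D_2,D_3$, which
meet pairwise at points over the $p_{ij}$. Conjugating back, we find
irreducible curves in $Y_N$, over $C_1,C_2,C_3$, which meet pairwise at
points over the $q_{ij}$. Join these three points by paths in the three
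curves. The result is a closed loop in $Y_N$, whose projection lies in
$\Omega$. Since $N$ is normal, $\Omega\cap N\ne\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qcerf}]
First let $n=2$. The lattice is commensurable with $\pi_1(Y)$, for a
congruence ball quotient $Y$, attached to some extension $E/F$. Here
$F\ne\Q$, by cocompactness. The group $\Aut(\C)$ acts transitively on
the finite set of embeddings of $F$, which has at least two elements.
By Jordan's lemma, some $\sigma\in\Aut(\C)$ fixes none of them.

By Theorem~\ref{thm:milne}, $X=Y^{\sigma^{-1}}$ is a congruence ball
quotient attached to $E/F$. Whichever embedding of $F$ defines $X$, the
hypothesis of Theorem~\ref{thm:construct} holds. The resulting surface
$Y_1$ is a finite cover of $X^{\sigma}=Y$. The subgroups $H_i$ from
Proposition~\ref{prop:triple} act cocompactly on lines, which are
convex, and so they are quasiconvex. By Minasyan's theorem,
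$\pi_1(Y_1)$ is not QCERF. Hence, neither is the given lattice.

For $n>2$, restrict the Hermitian form defining the lattice to a
$3$-dimensional $E$-subspace of signature $(2,1)$. The stabilizer of
the corresponding $2$-ball is a quasiconvex subgroup, commensurable
with a lattice of the kind just considered. It is not QCERF, and so
neither is the ambient lattice.
\end{proof}

\begin{remark}
\label{rem:agm}
Agol, Groves and Manning \cite{AGM} showed that, if all hyperbolic
groups were residually finite, then all of them would be QCERF. Thus,
Theorem~\ref{thm:qcerf} gives another route to the existence of a
hyperbolic group which is not residually finite, one that uses neither
Theorem~\ref{thm:st} nor Theorem~\ref{thm:gromov}.
\end{remark}

\end{document}
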